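\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\F{\mathbb{F}}
\def\Gm{\mathbb{G}_m}
\def\Qbar{\overline{\Q}}
\def\kbar{\overline{k}}
\def\hh{\widehat{h}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
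\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Preperiodic points of bounded period in one-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every one-parameter family of endomorphisms of $\P^N$ of degree at least two over a number field, the number of preperiodic points of bounded degree and bounded eventual period is bounded uniformly over all parameters of bounded degree. There is no hypothesis on $N$ or on the family. This reduces the Morton--Silverman conjecture for such a family to periodic points, and proves it for the members that have good reduction above a fixed prime. The result extends to all polarized endomorphisms the theorems of Manin and Cadoret--Tamagawa on $\ell$-primary torsion, and those of Doyle--Poonen and Ji--Xie in dimension one.
\end{abstract}

\maketitle

\section{Introduction}

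Let $K$ be a number field and let $B$ be a smooth, geometrically integral curve over $K$. A \textit{family} over $B$ is a morphism
\[f\colon B\times\P^N\to B\times\P^N,\qquad (t,x)\mapsto (t,f_t(x)),\]
where each $f_t$ is given by forms of degree $q\geq 2$. A point is \textit{preperiodic} if its orbit is finite, and its \textit{eventual period} is then the length of the cycle in that orbit. By Northcott's theorem, for each $t\in B(\Qbar)$ the map $f_t$ has only finitely many preperiodic points of any given degree over $K$. In this paper we show that, once the eventual period and the degree of $t$ are bounded, the number of these points is bounded independently of $t$.

The main ingredient concerns the curves that parametrize successive preimages of a point. Put $k=K(B)$ and view $f$ as an endomorphism of $\P^N_k$. A \textit{tower} is a sequence $x_0,x_1,\dots\in\P^N(\kbar)$ with $x_0\in\P^N(k)$ and $f(x_{n+1})=x_n$, such that $K$ is algebraically closed in each field $k_n=k(x_n)$ and $\delta_n=[k_n:k]$ tends to infinity. We write $C_n$ for the smooth projective curve over $K$ with function field $k_n$. Gonality always means gonality over $\Qbar$.

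\begin{theorem}\label{thm:gon}
If $(x_n)$ is a tower and $x_0$ is preperiodic, then the gonality of $C_n$ tends to infinity.
\end{theorem}

Theorem~\ref{thm:gon} is proved in Section~\ref{sec:preper}. Some hypothesis on $x_0$ is needed: for $f(z)=z^2$ and $x_0=t$, every $C_n$ is a projective line.

\subsection{Motivation and Previous Work}
Morton and Silverman \cite{MS} conjectured that the number of preperiodic points in $\P^N(L)$ of an endomorphism of degree $q\geq2$ over a number field $L$ is bounded in terms of $N$, $q$ and $[L:\Q]$. By Fakhruddin \cite{Fak03}, this implies uniform boundedness of torsion on abelian varieties. The conjecture has two parts: bounding the lengths of cycles, and bounding the trees of preimages attached to them. We settle the second part for one-parameter families.

For multiplication by a prime $\ell$ on an abelian variety, the tree attached to the origin is the $\ell$-primary torsion. Manin \cite{Manin} bounded it for elliptic curves over a fixed number field. Cadoret and Tamagawa bounded it for abelian schemes over a curve, first for rational points \cite{CT1} and then for points of bounded degree \cite{CT2}. Their proofs use the structure of $\ell$-adic Lie groups, which is not available for a general endomorphism.

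In dynamics, Faber, Hutz, Ingram, Jones, Manes, Tucker and Zieve \cite{FHIJMTZ} bounded iterated preimages in the family $z^2+t$, and Levin \cite{Levin} proposed a conjecture for families on $\P^1$. Doyle and Poonen \cite[Theorem 1.8]{DP} proved Theorem~\ref{thm:main} below for $z^q+t$.

The closest work is that of Ji and Xie \cite{JX}. They bound the iterated preimages of any marked point in any non-isotrivial one-parameter family on $\P^1$, which gives the case $N=1$ of our results. For $N\geq 2$ they conjecture a uniform bound outside a proper subvariety. They prove a uniform bound when the family has a non-empty bifurcation set and the marked point has a Zariski dense orbit. Their gonality theorem for $N\geq2$ likewise assumes bifurcation, and applies to generic sequences of curves. A preperiodic point never has a dense orbit. Moreover, a tower above it may lie in an invariant subvariety, possibly singular, on which the family is stable or even isotrivial. Theorem~\ref{thm:main} covers all of these cases. In particular, it proves the conjecture of Ji and Xie for preperiodic marked points over a curve, in every dimension and with no exceptional subvariety.

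\subsection{Strategy and Outline}
Suppose that a tower has bounded gonality. In Section~\ref{sec:reduce} we use a Weil restriction to replace it by a tower in which every $C_n$ has genus at most one. Cadoret and Tamagawa make a similar reduction for Galois towers in \cite{CT2}.

Such a tower has little ramification, so many of its sheets are graphs over small discs. In Section~\ref{sec:webs} we take limits of these graphs and obtain an equilibrium web, a notion due to Berteloot, Bianchi and Dupont \cite{BBD}. Counting unramified sheets is a standard way to construct laminar currents \cite{Duj}, and Ji and Xie \cite{JX} combine woven currents with arithmetic equidistribution to contradict bifurcation. In our setting the web may well exist, so we study its monodromy instead. We show that either the monodromy is finite, or the tower becomes a tower of isogenies after a base change. Section~\ref{sec:preper} excludes the first case by a rigidity argument and the second by reduction modulo a prime. In Section~\ref{sec:uniform} we combine Theorem~\ref{thm:gon} with Frey's theorem on points of bounded degree to obtain the following.

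\begin{theorem}\label{thm:main}
Let $f$ be a family over $B$ and let $D,m\geq1$. There is a constant $M=M(f,D,m)$ with the following property. For every $t\in B(\Qbar)$ with $[K(t):K]\leq D$, at most $M$ points $x\in\P^N(\Qbar)$ with $[K(x):K]\leq D$ are preperiodic for $f_t$ with eventual period at most $m$.
\end{theorem}

The same holds for families of polarized endomorphisms of projective varieties (Remark~\ref{rem:polarized}). When the periods can be bounded locally, we obtain a bound on all preperiodic points.

\begin{corollary}\label{cor:MS}
Let $f$ be a family over $B$ and let $D\geq1$. For $t\in B(\Qbar)$ of degree at most $D$ over $K$, let $P(t)$ be the number of preperiodic points of $f_t$ of degree at most $D$ over $K$.
\begin{enumerate}[\upshape(1)]
\item For each prime $p$, the function $P$ is bounded on the set of $t$ for which $f_t$ has good reduction at some prime of $K(t)$ above $p$.
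\item Suppose that some element of $\Gal(\Qbar/K)$ has no orbit of length at most $D$ on the points at infinity of $B$. Then $P$ is bounded.
\end{enumerate}
\end{corollary}

The constants are not effective. We do not bound periods in general, and we do not treat preimages of points with infinite orbit.

\section{Background and preliminary results}\label{sec:background}

Fix an embedding $\Qbar\subset\C$, and let $\omega$ be the Fubini--Study form on $\P^N$. Every endomorphism of $\P^N_k$ of degree $q$ comes from a family over some open subset of $B$, and we shrink $B$ freely.

\subsection{Heights}
Let $k'$ be a finite extension of $\C(B)$. A point $x\in\P^N(k')$ defines a morphism from a projective curve to $\P^N$, whose degree we denote by $\deg x$. The canonical height is
\[\hh(x)=\frac{1}{[k':\C(B)]}\lim_{n\to\infty}q^{-n}\deg f^n(x).\]
It satisfies $\hh\circ f=q\hh$, and $\deg x-[k':\C(B)]\hh(x)$ is bounded on $\P^N(k')$ \cite{CS}. Thus there is a constant $c=c(f,k')$ such that
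\begin{equation}\label{eq:zero}
\hh(x)=0\quad\Longleftrightarrow\quad \deg f^n(x)\leq c\ \text{ for all }n\geq0 .
\end{equation}

\begin{lemma}\label{lem:northcott}
The map $f$ has finitely many preperiodic points in $\P^N(k)$.
\end{lemma}

\begin{proof}
These points have degree at most some integer $c$. Two distinct morphisms of degree at most $c$ agree at no more than $2c$ points. So each of them is determined by its values at $2c+1$ fixed points $t\in B(\Qbar)$. The value at $t$ is a preperiodic point of $f_t$ in $\P^N(K(t))$, and there are finitely many of those.
\end{proof}

We also use the following theorem of Fakhruddin \cite[Corollary 2.2]{Fak03}.

\begin{theorem}\label{thm:embed}
Let $\phi$ be an endomorphism of a projective variety $X$ over an infinite field, with $\phi^*\cL\cong\cL^{\otimes q}$ for an ample line bundle $\cL$. Then $X$ has a projective embedding such that $\phi$ extends to an endomorphism of degree $q$ of the ambient projective space.
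\end{theorem}

\subsection{The Green function}\label{sec:green}
Shrink $B$ so that it is affine and $f$ lifts to homogeneous maps $F_t\colon\C^{N+1}\to\C^{N+1}$, with coefficients regular on $B$ and $F_t^{-1}(0)=\{0\}$. The \textit{Green function}
\[G(t,z)=\lim_{n\to\infty}q^{-n}\log\|F_t^n(z)\|\]
is a locally uniform limit on $B(\C)\times(\C^{N+1}\setminus\{0\})$, so it is continuous and plurisubharmonic. It satisfies $G(t,F_t(z))=qG(t,z)$. Write $G(t,z)=\log\|z\|+u(t,[z])$. If $s$ is a local coordinate at a point at infinity of $B$, then the Nullstellensatz and the usual telescoping sum give
\begin{equation}\label{eq:growth}
\sup_x|u(t,x)|=O(\log|s|^{-1})\qquad\text{as }s\to0 .
\end{equation}

By a \textit{surface over $B$} we mean a connected Riemann surface $V$ with a local biholomorphism $t\colon V\to B(\C)$. The family acts on holomorphic maps $\gamma\colon V\to\P^N$ by $(f\gamma)(v)=f_{t(v)}(\gamma(v))$.

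\begin{definition}
A holomorphic map $\gamma\colon V\to\P^N$ is \textit{null} if $G(t,\widetilde\gamma)$ is harmonic for every local holomorphic lift $\widetilde\gamma$ of $\gamma$ to $\C^{N+1}\setminus\{0\}$.
\end{definition}

Equivalently, $\gamma$ has a lift with $G(t,\widetilde\gamma)=0$ on every disc. If $\gamma$ is null, then so is $f\gamma$.

\begin{lemma}\label{lem:montel}
Let $\gamma_j\colon V\to\P^N$ be holomorphic maps. Suppose that on every disc in $V$ they have lifts with $G(t,\widetilde\gamma_j)\to0$ locally uniformly. Then a subsequence converges locally uniformly to a null map.
\end{lemma}

\begin{proof}
Since $u$ is locally bounded, so is $\log\|\widetilde\gamma_j\|$, uniformly in $j$. Apply Montel's theorem and the continuity of $G$.
\end{proof}

The next lemma is a form of the relation between stability and height zero established by Gauthier and Vigny \cite{GV}.

\begin{lemma}\label{lem:null}
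Let $B'$ be a connected complex algebraic curve that is \'etale over $B_\C$. The null maps $B'(\C)\to\P^N$ are exactly the points of $\P^N(\C(B'))$ of canonical height zero.
\end{lemma}

\begin{proof}
If $\hh(\gamma)=0$, then $dd^cG(t,\widetilde\gamma)=\lim q^{-n}(f^n\gamma)^*\omega=0$ by \eqref{eq:zero}. So $\gamma$ is null.

Conversely, let $\gamma$ be null, and let $s$ be a coordinate at a puncture of $B'$. On the universal cover of a punctured disc, choose a lift with $G(t,\widetilde\gamma)=0$. This lift is unique up to a constant of modulus one, so $s^{-\theta}\widetilde\gamma$ is single valued for some real $\theta$. By \eqref{eq:growth} it has polynomial growth, and so it is meromorphic at $s=0$. Hence $\gamma$ is algebraic.

The function $h=-u(t,\gamma)$ satisfies $dd^ch=\gamma^*\omega$ on $B'$. By \eqref{eq:growth}, near each puncture it is the sum of a smooth function and $c\log|s|$, where $|c|$ is bounded independently of $\gamma$. Stokes' theorem now bounds $\deg\gamma$ independently of $\gamma$. The same bound holds for every $f^n\gamma$, so $\hh(\gamma)=0$.
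\end{proof}

\subsection{Equilibrium measures}
Let $\phi$ be an endomorphism of $\P^N$ of degree $q$ over a number field $L$. Let $Z$ be a geometrically integral subvariety of dimension $d\geq1$ with $\phi(Z)=Z$. Its \textit{equilibrium measure} is the probability measure
\[\mu=\lim_{n\to\infty}\frac{(\phi^n)^*\omega^d|_Z}{q^{nd}\deg Z}\]
on $Z(\C)$.

\begin{theorem}\label{thm:measure}
The measure $\mu$ has the following properties.
\begin{enumerate}[\upshape(1)]
\item It is invariant and ergodic, and gives no mass to proper subvarieties of $Z$.
\item The smallest singular value of $D_x\phi^n$ on $T_xZ$, for the Fubini--Study metric, tends to infinity in $\mu$-measure.
\item Let $\psi$ be a continuous function on $Z(\C)$ and let $\varepsilon>0$. There are $\eta>0$ and a proper closed subset $Z'\subset Z$ such that, for every $y\in (Z\setminus Z')(\Qbar)$ of arithmetic canonical height less than $\eta$, the average of $\psi$ over the $\Gal(\Qbar/L)$-orbit of $y$ is within $\varepsilon$ of $\int\psi\,d\mu$.
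\end{enumerate}
\end{theorem}

\begin{proof}
On a resolution of $Z$, the map $\phi$ induces a rational map with dynamical degrees $1,q,\dots,q^d$, so its topological degree is dominant. For such a map, the normalized pullbacks of any smooth probability measure converge to a mixing measure that gives no mass to proper subvarieties and has only positive Lyapunov exponents. See \cite[Theorems 2.1 and 3.1]{Guedj} and \cite[Sections 1 and 5]{DNT}. This gives (1). By Oseledets' theorem it also gives (2) for a metric on the resolution. That metric and the Fubini--Study metric are comparable up to a factor that is finite almost everywhere, and $\mu$ is invariant, so (2) follows.

Yuan's theorem \cite[Section 3]{Yuan} says that the Galois orbits of a generic sequence of points with heights tending to zero equidistribute to $\mu$. Since $Z$ has countably many closed subsets, a failure of (3) would produce a sequence contradicting this.
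\end{proof}

We also need the function field version of Yuan's theorem, due to Faber \cite[Theorem 1.1]{Faber} and Gubler \cite{Gubler}.

\begin{theorem}\label{thm:faber}
Let $Y\subset\P^N$ be an integral subvariety over $\Qbar(B)$ with $f(Y)=Y$. Let $y_j$ be closed points of $Y$ with $\hh(y_j)\to0$, such that each proper closed subset contains $y_j$ for only finitely many $j$. Then for every $t\in B(\Qbar)$, the Galois orbits of the $y_j$ equidistribute to the canonical measure on the Berkovich analytification of $Y$ at $t$.
\end{theorem}

Suppose that the closure of $Y$ in $B\times\P^N$ has an integral fibre $Y_t$ at $t$. Since $f$ has good reduction at $t$, the canonical measure is then the Dirac mass at the point that reduces to the generic point of $Y_t$.

\subsection{Gonality}
Gonality does not decrease when one passes to a cover. We use two further facts. The first was deduced by Frey \cite{Frey} from Faltings' theorem on subvarieties of abelian varieties.

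\begin{theorem}\label{thm:frey}
A geometrically integral curve over a number field with infinitely many points of degree at most $D$ has gonality at most $2D$.
\end{theorem}

The second is the Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti}.

\begin{theorem}\label{thm:CS}
Suppose that a function field of genus $g$ over $\Qbar$ is the compositum of two subfields of genera $g_1,g_2$ and indices $d_1,d_2$. Then $g\leq d_1g_1+d_2g_2+(d_1-1)(d_2-1)$.
\end{theorem}

\section{Reducing to towers of genus at most one}\label{sec:reduce}

We can \textit{shift} a tower by replacing $k$ with $k_m$ and $x_n$ with $x_{n+m}$. We can also replace $f$ with $f^s$ and $x_n$ with $x_{sn}$, or replace $K$ with a finite extension. Each operation gives a tower whose curves, over $\Qbar$, form a subsequence of the original ones.

\begin{lemma}\label{lem:pencils}
Let $(x_n)$ be a tower of bounded gonality. After a shift, there are function fields $k_0'\subset k_1'\subset\cdots$ over $K$ of genus at most one, with $k_n'\subset k_n$ and $k_n=k_0\otimes_{k_0'}k_n'$.
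\end{lemma}

\begin{proof}
After a shift, all the $C_n$ have the same gonality $d$. Put $L_n=\Qbar k_n$, and let $W_n\subset\Pic^d(C_{n,\Qbar})$ be the closed set of line bundles with $h^0\geq2$. By the minimality of $d$, each $\cL\in W_n$ has $h^0=2$ and no base points. So it determines a rational subfield $E(\cL)\subset L_n$ of index $d$.

Let $\cL\in W_{n+1}$, with a basis of sections $s_0,s_1$, and put $\varphi=s_0/s_1$. The field $L_n(\varphi)$ has gonality at least $d$, so its degree over $\Qbar(\varphi)$ is at least $d$. Therefore
\begin{equation}\label{eq:generate}
L_{n+1}=L_nE(\cL).
\end{equation}
The norm $\Nm(Ts_1-s_0)$ from $C_{n+1}$ to $C_n$ is a polynomial in $T$ with coefficients in $H^0(\Nm\cL)$. It equals $\Nm(s_1)$ times the minimal polynomial of $\varphi$. Since $\varphi$ is not constant, its coefficients are not all proportional, and so $\Nm\cL\in W_n$. If $r_0,r_1$ is a basis of $H^0(\Nm\cL)$, the polynomial has the form $P(T)r_1-Q(T)r_0$ with $P,Q\in\Qbar[T]$. Hence $r_0/r_1=P(\varphi)/Q(\varphi)$, and
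\begin{equation}\label{eq:nested}
E(\Nm\cL)\subset E(\cL).
\end{equation}

The images in $W_n$ of the sets $W_m$, for $m\geq n$, form a decreasing sequence of non-empty closed sets. They stabilize to a set $W_n^\infty$, and the norm maps $W_{n+1}^\infty$ onto $W_n^\infty$. Let $M_n$ be the compositum of the fields $E(\cL)$ for $\cL\in W_n^\infty$. By \eqref{eq:generate} and \eqref{eq:nested}, we have $M_n\subset M_{n+1}$ and $L_{n+1}=L_nM_{n+1}$. So $[L_n:M_n]$ is non-increasing, and after a shift it is constant. Then $L_n=L_0\otimes_{M_0}M_n$. The field $M_n$ is stable under $\Gal(\Qbar/K)$, so $M_n=\Qbar k_n'$ with $k_n'=M_n\cap k_n$. This gives $k_n=k_0\otimes_{k_0'}k_n'$.

Finally, $M_n$ is the compositum of at most $d$ rational subfields, each of index $d$ in $L_n$. Theorem~\ref{thm:CS} therefore bounds its genus in terms of $d$. Since $[M_n:M_0]=\delta_n\to\infty$, the Riemann--Hurwitz formula shows that no $M_n$ has genus greater than one.
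\end{proof}

\begin{proposition}\label{prop:reduce}
Suppose that Theorem~\ref{thm:gon} is false. Then it has a counterexample, possibly with different $N$ and $B$, such that
\begin{enumerate}[\upshape(a)]
\item every $C_n$ has genus at most one;
\item the $x_n$ lie in, and are Zariski dense in, a geometrically integral subvariety $Y\subset\P^N_k$ of positive dimension with $f(Y)=Y$;
\item $x_0$ is not periodic.
\end{enumerate}
\end{proposition}

\begin{proof}
Gonality is non-decreasing in a tower, so a counterexample has bounded gonality. Apply Lemma~\ref{lem:pencils}, and let $X$ be the Weil restriction of $\P^N$ from $k_0$ to $k_0'$. Geometrically, $X$ is a product of projective spaces, on which the restriction $f'$ of $f$ acts as the product of the conjugates of $f$. So $f'$ pulls back the anticanonical bundle to its $q$-th power. By Theorem~\ref{thm:embed}, it extends to a projective space over $k_0'$.

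The point $x_n\in\P^N(k_0\otimes_{k_0'}k_n')$ corresponds to a point $x_n'\in X(k_n')$. We have $f'(x_{n+1}')=x_n'$, and $x_0'$ is preperiodic. The point $x_n$ is defined over the compositum of $k_0$ and $k_0'(x_n')$. Hence $[k_0'(x_n'):k_0']\geq\delta_n$, and $k_0'(x_n')=k_n'$. Thus $(x_n')$ is a tower satisfying (a), and we rename it $(x_n)$.

If $x_n$ is periodic, then it is an iterate of $x_0$ and $\delta_n=1$. So a shift gives (c), and the $x_n$ are then distinct. The closures of the sets $\{x_n:n\geq m\}$ in $\P^N_{\kbar}$ stabilize as $m$ grows. After another shift they all equal one closed set $Y_\infty$. This set has no isolated points, and $f(Y_\infty)=Y_\infty$. So some iterate $f^s$ maps each of its components onto itself.

Let $Y$ be a component. For some $i$ with $0\leq i<s$, those points $x_{i+sn}$ that lie in $Y$ are dense in $Y$. There are infinitely many of them, so by invariance every $x_{i+sn}$ lies in $Y$. As the closure of these points, $Y$ is defined over some $k_m$. Passing to $f^s$ and shifting gives (b).
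\end{proof}

\section{Towers of genus at most one}\label{sec:webs}

In this section $(x_n)$ is any tower satisfying (a) and (b) of Proposition~\ref{prop:reduce}. We do not assume that $x_0$ is preperiodic. Our goal is the following dichotomy.

\begin{proposition}\label{prop:dichotomy}
At least one of the following holds.
\begin{enumerate}[\upshape(I)]
\item For some finite extension $k'$ of $\C(B)$, the points of $Y(k')$ of canonical height zero are Zariski dense in $Y$.
\item There is a non-constant morphism $A\to C_0$ over $\Qbar$, where $A$ is $\Gm$ or an elliptic curve, such that the normalization of $C_n\times_{C_0}A$ is finite \'etale over $A$ for every $n$.
\end{enumerate}
\end{proposition}

We shrink $B\subset C_0$ as in Section~\ref{sec:green}. We also arrange that $x_0$ has a nowhere vanishing lift $\widetilde x_0$ on $B$, and that the closure $\cY\subset B\times\P^N$ of $Y$ has geometrically integral fibres $Y_t$. For $t\in B(\Qbar)$, let $\mu_t$ be the equilibrium measure of $f_t$ on $Y_t$.

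The field $\Qbar(B)$ is countable. By (b), we can therefore fix an infinite set $\cN$ of indices such that each proper closed subset of $Y_{\Qbar(B)}$ contains $x_n$ for only finitely many $n\in\cN$. We regard $x_n$ as a morphism $C_n\to\P^N$, and we write $[y]$ for the Dirac mass at a point $y$.

\begin{lemma}\label{lem:equi}
Let $t\in B(\Qbar)$, and put $m_n=\delta_n^{-1}\sum_c[x_n(c)]$, where $c$ runs over the points above $t$ at which $C_n\to C_0$ is unramified. Every weak limit of the $m_n$ along $\cN$ has the form $\kappa\mu_t$ with $0\leq\kappa\leq1$.
\end{lemma}

\begin{proof}
We first show that $m_n(Z)\to0$ along $\cN$ for each proper closed subset $Z\subset Y_t$ over $\Qbar$. Choose a form $P$ over $\Qbar$ that vanishes on $Z$ but not on $Y_t$. On the Berkovich analytification of $Y$ at $t$, the function
\[y\mapsto |P(y)|_t\big/\max_i|y_i|_t^{\deg P}\]
is continuous, is at most $1$, and equals $1$ on the support of the canonical measure. Since $\hh(x_n)=q^{-n}\hh(x_0)$, Theorem~\ref{thm:faber} shows that its average over the conjugates of $x_n$ tends to $1$. At an unramified point $c$ with $x_n(c)\in Z$, its value is at most the absolute value of a uniformizer at $t$. Hence $m_n(Z)\to0$.

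The measure $m_n$ has mass at most one and is invariant under $\Gal(\Qbar/K(t))$. It is supported on $f_t^{-n}(x_0(t))$, where the arithmetic canonical height is $O(q^{-n})$. The lemma now follows from Theorem~\ref{thm:measure}(3).
\end{proof}

\subsection{Webs}
Let $V$ be a surface over $B$. Let $\cK(V)$ be the space of null maps $\gamma$ with $\gamma(v)\in Y_{t(v)}$ for all $v\in V$, with the topology of locally uniform convergence. It is metrizable, it is compact by Lemma~\ref{lem:montel}, and $f$ acts on it continuously. We write $\ev_v(\gamma)=\gamma(v)$.

\begin{definition}
A \textit{web} on $V$ is an $f$-invariant probability measure $\nu$ on $\cK(V)$ such that $(\ev_v)_*\nu=\mu_{t(v)}$ whenever $t(v)\in B(\Qbar)$.
\end{definition}

\begin{lemma}\label{lem:unique}
There is at most one web on $V$.
\end{lemma}

\begin{proof}
Fix $v\in V$ with $t=t(v)$ algebraic, and a local coordinate $s$ centred at $v$. Given a web $\nu$, disintegrate it along $\ev_v$ as $\nu=\int\nu_x\,d\mu_t(x)$. We show that almost every $\nu_x$ is a Dirac mass. Applied to the average of two webs, this proves the lemma.

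For $j\geq1$, let $\Delta_j\subset\cK(V)^2$ be the compact set of pairs $(\gamma,\gamma')$ that agree modulo $s^j$. For such a pair put $x=\gamma(v)$, and write $\gamma-\gamma'=\xi_js^j+O(s^{j+1})$ in a chart at $x$. For any holomorphic map $\Phi(s,\cdot)$ defined near $(0,x)$,
\[\Phi(s,\gamma)-\Phi(s,\gamma')=D_x\Phi(0,\cdot)(\xi_j)\,s^j+O(s^{j+1}).\]
Taking $\Phi$ to be a change of chart shows that $\xi_j$ is a well-defined tangent vector. Taking $\Phi$ to be the equations of $\cY$ shows that $\xi_j\in T_xY_t$. Taking $\Phi=f^n$ shows that
\begin{equation}\label{eq:jets}
\xi_j(f^n\gamma,f^n\gamma')=D_xf_t^n\bigl(\xi_j(\gamma,\gamma')\bigr).
\end{equation}
The function $\|\xi_j\|$ is continuous on $\Delta_j$, so the left side of \eqref{eq:jets} is uniformly bounded.

Put $\lambda=\int\nu_x\otimes\nu_x\,d\mu_t(x)$. This measure is carried by $\Delta_1$, and under it $x$ has law $\mu_t$. By \eqref{eq:jets} and Theorem~\ref{thm:measure}(2), we have $\xi_j=0$ at $\lambda$-almost every point of $\Delta_j$. So $\lambda(\Delta_j\setminus\Delta_{j+1})=0$ for all $j$. By the identity theorem, $\lambda$ is carried by the diagonal, as required.
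\end{proof}

If $V'\to V$ is a map of surfaces over $B$, then pullback $\cK(V)\to\cK(V')$ is continuous and injective, hence a homeomorphism onto its image. By Lemma~\ref{lem:unique}, it takes a web on $V$ to \emph{the} web on $V'$, and so it identifies their supports.

Let $H_n(V)$ be the set of holomorphic maps $\sigma\colon V\to C_n(\C)$ that lift $t$. Such a map takes values at unramified points, and is determined by its value at any one point. So each element of $H_n(V)$ has at most $\delta_{n+1}/\delta_n$ lifts to $H_{n+1}(V)$. The ratio $\#H_n(V)/\delta_n$ is therefore non-increasing, and we denote its limit by $p(V)$.

\begin{lemma}\label{lem:exist}
If $p(V)>0$, then there is a web on $V$.
\end{lemma}

\begin{proof}
Let $\gamma=x_n\circ\sigma$ with $\sigma\in H_n(V)$. On a disc we can extract a $q^n$-th root to find a lift with $F_t^n(\widetilde\gamma)=\widetilde x_0$. Then $G(t,\widetilde\gamma)=q^{-n}G(t,\widetilde x_0)$. By Lemma~\ref{lem:montel}, all these maps together with $\cK(V)$ form a compact set. Moreover, any neighbourhood of $\cK(V)$ contains those with $n$ large. Hence the measures
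\[\frac{1}{\#H_n(V)}\sum_{\sigma\in H_n(V)}[x_n\circ\sigma],\qquad n\in\cN,\]
have a limit point $\nu_0$ that is a probability measure on $\cK(V)$.

By Lemma~\ref{lem:equi}, we have $(\ev_v)_*\nu_0\leq p(V)^{-1}\mu_{t(v)}$ whenever $t(v)$ is algebraic. Since $\mu_{t(v)}$ is invariant, the same inequality holds for each $f^i_*\nu_0$. It therefore holds for any limit point $\nu$ of the Ces\`aro averages of these measures. The measure $\nu$ is invariant. So $(\ev_v)_*\nu$ is an invariant probability measure that is absolutely continuous with respect to the ergodic measure $\mu_{t(v)}$, and the two are equal.
\end{proof}

\subsection{Monodromy}
For $b\in C_0(\C)$, put
\[r_n(b)=1-\frac{\#\{c\in C_n(\C)\text{ above }b\}}{\delta_n}.\]
This is non-decreasing in $n$. Let $r(b)$ be its limit, and write $r(E)=\sum_{b\in E}r(b)$. If $g_n$ is the genus of $C_n$, the Riemann--Hurwitz formula gives $\sum_br_n(b)=2-2g_0+(2g_n-2)/\delta_n$. Since $g_n\leq1$,
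\begin{equation}\label{eq:RH}
\sum_br(b)\leq2-2g_0 .
\end{equation}
Let $S$ consist of the points outside $B$ and the points with $r(b)\geq1/2$. This is a finite set of algebraic points. Let $U=C_0(\C)\setminus S$, and let $\widetilde U$ be its universal cover.

\begin{lemma}\label{lem:global}
There is a web on $\widetilde U$.
\end{lemma}

\begin{proof}
Each point of $U$ lies in a disc $E\subset U$ with $r(E)<1/2$. A component of the preimage of $E$ in $C_n(\C)$ of degree $e\geq2$ has total ramification at least $e-1\geq e/2$. So $p(E)\geq1-2r(E)>0$, and there is a web on $E$.

If two such discs meet, their webs restrict to the same web on any disc in the intersection. Hence every map in the support of the web on $E$ can be continued along every path in $U$, and it stays in the supports of the local webs. By the monodromy theorem it extends to $\widetilde U$. We transport the web on $E$ to $\cK(\widetilde U)$ by this extension. The resulting measure is invariant and restricts to the local web on each disc, so it is a web.
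\end{proof}

Call this web $\nu$. By Lemma~\ref{lem:unique}, the deck group $\pi_1(U)$ preserves $\nu$, so it acts on $\supp\nu$. Let $\Gamma$ be the image of this action. For $b\in S$, let $e_b\in\{1,2,\dots,\infty\}$ be the order in $\Gamma$ of a small loop around $b$. We set $1/\infty=0$.

\begin{lemma}\label{lem:local}
For $b\in S$ we have $r(b)\geq1-1/e_b$. If equality holds and $e_b$ is finite, then every ramification index of every $C_n$ above $b$ divides $e_b$.
\end{lemma}

\begin{proof}
Let $\alpha_n(j)$ be $j/\delta_n$ times the number of points of $C_n$ above $b$ with ramification index $j$. Then
\[\sum_j\alpha_n(j)=1\qquad\text{and}\qquad\sum_j\frac{\alpha_n(j)}{j}=1-r_n(b).\]

We claim that if $\alpha=\limsup_n\alpha_n(j)$ is positive, then $e_b$ is finite and divides $j$. Choose a disc $E$ around $b$ such that $E^*=E\setminus\{b\}$ lies in $U$ and $2j\,r(E^*)<\alpha$. Let $V$ be the connected cover of $E^*$ of degree $j$.

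Consider a component of the preimage of $E$ in $C_n(\C)$, with $m$ points above $b$ and total ramification $R$ over $E^*$. Its Euler characteristic is $m-R$, which is at most $1$. If $R\geq1$, then $m\leq2R$. So the components with $R\geq1$ contain at most $2\delta_nr(E^*)$ points above $b$ in all. Every other point of index $j$ above $b$ lies in a component that is a cyclic cover of $E$ of degree $j$, and it gives $j$ elements of $H_n(V)$. Thus $p(V)\geq\alpha-2j\,r(E^*)>0$, and there is a web on $V$. This web and $\nu$ have the same pullback to the universal cover of $E^*$. So the $j$-th power of the loop fixes $\supp\nu$ pointwise, which proves the claim.

If $e_b=\infty$, the claim gives $r(b)=1$. If $e_b$ is finite, it gives
\[1-r_n(b)\leq\frac{\alpha_n(e_b)}{e_b}+\frac{1-\alpha_n(e_b)}{2e_b}+o(1).\]
Hence $r(b)\geq1-1/e_b$, and equality forces $\alpha_n(e_b)\to1$. Suppose that a point of some $C_m$ above $b$ has index not dividing $e_b$. Then no point above it has index $e_b$. So $\alpha_n(e_b)\leq1-1/\delta_m$ for all $n\geq m$, and equality fails.
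\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
The group $\Gamma$ is a quotient of the fundamental group of the orbifold $(C_0,(e_b)_{b\in S})$. By \eqref{eq:RH} and Lemma~\ref{lem:local}, the Euler characteristic of this orbifold satisfies
\begin{equation}\label{eq:chi}
\chi=2-2g_0-\sum_{b\in S}\Bigl(1-\frac1{e_b}\Bigr)\ \geq\ \sum_{b\in S}\Bigl(r(b)-1+\frac1{e_b}\Bigr)+\sum_{b\notin S}r(b)\ \geq\ 0 .
\end{equation}

If $\chi>0$, then the orbifold group is finite, and so is $\Gamma$. The maps in $\supp\nu$ therefore descend to a finite \'etale cover $B'$ of $U$. By Lemma~\ref{lem:null}, they are points of $Y(\C(B'))$ of height zero. At any point above an algebraic parameter $t$, their values fill out $\supp\mu_t$, which is Zariski dense in $Y_t$. This gives (I).

If $\chi=0$, then every summand in the middle of \eqref{eq:chi} vanishes. So the tower is unramified outside $S$. By Lemma~\ref{lem:local}, its ramification indices above $b\in S$ divide $e_b$ whenever $e_b$ is finite. After we omit the points with $e_b=1$, the orbifold is either a curve of genus one, or $\P^1$ with one of the signatures
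\[(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).\]
In each case, $C_0\setminus\{b:e_b=\infty\}$ has a finite cover $A$ by $\Gm$ or an elliptic curve that has index $e_b$ at every point above $b$ and is unramified elsewhere. This cover is defined over $\Qbar$ because $S$ is. Abhyankar's lemma gives (II).
\end{proof}

\section{Preperiodic towers}\label{sec:preper}

We keep the notation of Section~\ref{sec:webs}. From now on $x_0$ is preperiodic but not periodic. We show that neither case of Proposition~\ref{prop:dichotomy} can occur.

\subsection{Dense points of height zero}
The argument here is related to the geometric Northcott property of \cite{GV}. We prove what we need directly.

\begin{proposition}\label{prop:caseI}
Case \textup{(I)} does not occur.
\end{proposition}

\begin{proof}
Suppose that it does, and write $k'=\C(B')$ with $B'$ \'etale over $B_\C$. Let $\cZ$ be the set of points of height zero in $Y(k')$, so that $f(\cZ)\subset\cZ$. The morphisms of a given degree from the compactification of $B'$ to $\P^N$ form a quasi-projective scheme. On this scheme each condition $\deg f^n\gamma\leq c$ is closed, because degrees can only drop under specialization. By \eqref{eq:zero}, the set $\cZ$ is therefore a finite union of quasi-projective varieties.

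We claim that $\ev_v\colon\cZ\to\P^N$ has finite fibres for every $v\in B'(\C)$. If not, there are a point $v_1$, a smooth connected algebraic curve $Z$, and a non-constant morphism $z\mapsto\gamma_z$ from $Z$ to $\cZ$ such that $\gamma_z(v_1)$ is constant. Put $\Phi(z,v)=\gamma_z(v)$. Using local lifts $\widetilde\Phi$, define a positive measure on $Z$ for each $v$ by
\[\rho_v=dd^c_z\,G\bigl(t(v),\widetilde\Phi(z,v)\bigr).\]
Let $\psi\geq0$ be a test function supported in a disc in $Z$. Each $\gamma_z$ is null by Lemma~\ref{lem:null}, so
\[v\mapsto\int\psi\,d\rho_v=\int G\bigl(t(v),\widetilde\Phi(z,v)\bigr)\,dd^c\psi(z)\]
is harmonic. This function is non-negative and vanishes at $v_1$, so it vanishes identically. Thus $\rho_v=0$ for all $v$.

This means that $z\mapsto-u(t(v),\Phi(z,v))$ has $dd^c$ equal to $\Phi(\cdot,v)^*\omega$. It is then a bounded subharmonic function on an algebraic curve, and hence constant. So $\Phi(\cdot,v)$ is constant for every $v$. This contradicts the choice of $Z$ and proves the claim.

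By (I), the evaluation map $\cZ\times B'\to\cY\times_BB'$ is dominant. Its image therefore contains a dense open set, and infinitely many $x_n$ lie in the generic fibre of that set. Fix such an $n$, and let $C'$ be the curve with function field $k'(x_n)$. For all but finitely many $c\in C'(\C)$, with image $v\in B'$, there is a $\gamma\in\cZ$ with $\gamma(v)=x_n(c)$.

The point $x_n(c)$ is preperiodic, so the iterates of $\gamma$ take finitely many values at $v$. By the claim, $\gamma$ is preperiodic. There are countably many preperiodic points in $\P^N(k')$ and uncountably many $c$. So a single $\gamma$ agrees with $x_n$ at infinitely many $c$, and $x_n=\gamma\in Y(k')$. Since $C_n$ is geometrically integral, this gives $\delta_n\leq[k':\C(B)]$ for infinitely many $n$, which is impossible.
\end{proof}

\subsection{Towers of isogenies}
We now use the fact that the whole tower is defined over one number field to construct an infinite backward orbit over a finite field.

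\begin{proposition}\label{prop:caseII}
Case \textup{(II)} does not occur.
\end{proposition}

\begin{proof}
Suppose that it does. Enlarge $K$ so that the group $A$ and the map $A\to C_0$ are defined over $K$, and embed $K(A)$ in $\kbar$. The constant fields of the composita $K(A)k_n$ increase with $n$ and have degree at most $[K(A):k]$ over $K$. After enlarging $K$ again, we may assume that they all equal $K$.

Let $A_n$ be the normalization of $A$ in $K(A)k_n$. It is geometrically integral and finite \'etale over $A=A_0$, and $x_n$ is a morphism $A_n\to\P^N$ over $K$. Choose compatible points $o_n\in A_n(\Qbar)$ above the identity of $A$. With these origins, the $A_n$ are algebraic groups over $\Qbar$, which we write additively. The maps $A_{n+1}\to A_n$ are then isogenies of degree at most $q^N$. Let $P_n\subset A_n(\Qbar)$ be the group of torsion points whose order has no prime factor greater than $q^N$. It is the full preimage of $P_0$, so it is stable under $\Gal(\Qbar/K)$.

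\smallskip
\noindent\textit{Choice of a prime.} There are $i,j\geq1$ with $f^{i+j}(x_0)=f^i(x_0)$, and we have $f^j(x_0)\neq x_0$. Spread $A$ out to a torus or an abelian scheme over a ring of $S$-integers of $K$. On a dense open subscheme, the pullback of $f$ is a morphism of degree $q$, and $x_0$ and $f^j(x_0)$ are disjoint sections. Choose a prime $\mathfrak P$ of $\Qbar$, of residue characteristic $p>q^N$, such that the fibre at $\mathfrak P$ meets this subscheme. The subscheme then omits only finitely many geometric points of that fibre, say $c$ of them.

Choose a prime $\ell>\max(c,p)$, and enlarge $K$ so that $A[\ell]\subset A(K)$. Let $\F$ be the residue field of $K$ at $\mathfrak P$. Let $\phi\in\Gal(\Qbar/K)$ be an element of the decomposition group of $\mathfrak P$ that lifts the Frobenius of $\F$.

\smallskip
\noindent\textit{Fixed points of $\phi$.} The group law on $A_n$ is determined by its origin. So $\phi$ acts on $A_n(\Qbar)$ by
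\[\phi(w)=\lambda_n(w)+\phi(o_n),\]
where $\lambda_n$ is a group automorphism lying over $\lambda_0=\phi$. Note that $\phi(o_n)\in P_n$.

Reduction modulo $\mathfrak P$ is injective on $P_0$, so $\phi$ has finitely many fixed points there. Hence $\lambda_n-1$ has finite kernel on $P_n$. The group $P_n$ is a finite product of groups of the form $\Q_r/\Z_r$, so $\lambda_n-1$ is surjective on it. The fixed points of $\phi$ in $P_n$ therefore form a finite non-empty set. Passing to the inverse limit, we obtain a compatible sequence of fixed points $z_n\in P_n$.

Each $\tau\in A[\ell]$ has a unique lift $\tau_n\in A_n[\ell]$, and $\lambda_n(\tau_n)=\tau_n$. So $w_n=z_n+\tau_n$ is also a compatible sequence of fixed points of $\phi$. As $\tau$ varies, the torsion point $w_0$ has at least $\ell>c$ different reductions. We choose $\tau$ so that $w_0$ reduces into the open subscheme above.

\smallskip
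\noindent\textit{The contradiction.} Let $\overline f$ be the reduction of the member of the family at $w_0$, and let $y_n$ be the reduction of $x_n(w_n)$. The point $x_n(w_n)$ is fixed by $\phi$, so $y_n\in\P^N(\F)$. We also have $\overline f(y_{n+1})=y_n$. Since $\P^N(\F)$ is finite, two of the $y_n$ coincide, and so $y_0$ is periodic. Together with $\overline f^{\,i+j}(y_0)=\overline f^{\,i}(y_0)$, this gives $\overline f^{\,j}(y_0)=y_0$. But the sections $x_0$ and $f^j(x_0)$ are disjoint at the reduction of $w_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gon}}
If the theorem were false, Proposition~\ref{prop:reduce} would give a tower satisfying (a), (b) and (c), with $x_0$ preperiodic. By Proposition~\ref{prop:dichotomy}, this tower would satisfy (I) or (II). These cases are excluded by Propositions~\ref{prop:caseI} and~\ref{prop:caseII}.\qed

\section{Uniform bounds}\label{sec:uniform}

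\subsection{Proof of Theorem \ref{thm:main}}
The passage from gonality to a uniform bound follows the pattern of \cite{DP}. Put $D'=D^2$, so that the pairs $(t,x)$ in the theorem have degree at most $D'$ over $K$.

Each preperiodic point of $\P^N(\kbar)$ with eventual period at most $m$ determines an integral curve in $B\times\P^N$ that is finite over $B$. Call such a curve \textit{rich} if it has infinitely many points of degree at most $D'$ over $K$. The image of a rich curve under $f$ is rich.

We claim that there are only finitely many rich curves. Suppose not. For each $n$, only finitely many of our points reach their cycle in exactly $n$ steps. By K\"onig's lemma, there are therefore distinct preperiodic points $x_n\in\P^N(\kbar)$ with $f(x_{n+1})=x_n$, all of whose curves are rich. The constant field of $k(x_n)$ embeds in the residue field of every smooth point of the corresponding curve, so it has degree at most $D'$ over $K$. These constant fields increase with $n$, and hence stabilize to a number field $K'$.

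Replace $K$ by $K'$ and $k$ by $k(x_{n_0})$ for a large $n_0$, and renumber. By Lemma~\ref{lem:northcott}, applied to each $k(x_n)$, the degrees $[k(x_n):k]$ tend to infinity. So $(x_n)$ is a tower. Its gonality is at most $2D'$ by Theorem~\ref{thm:frey}. This contradicts Theorem~\ref{thm:gon} and proves the claim.

We return to the original $K$ and $B$. Let $R\subset B\times\P^N$ be the union of the rich curves and the locus of periodic points of period at most $m$. Both $R$ and $f^{-1}(R)$ are finite over $B$. Every curve in $f^{-1}(R)$ has eventual period at most $m$, and those not contained in $R$ are not rich. So $f^{-1}(R)\setminus R$ has finitely many points of degree at most $D'$. Let $T$ be their image in $B$.

Let $(t,x)$ be as in the theorem, with $t\notin T$. Its orbit enters $R$, and it avoids $f^{-1}(R)\setminus R$ because it consists of points of degree at most $D'$. Hence $(t,x)\in R$. The fibres of $R\to B$ have bounded size, which gives the bound for $t\notin T$. Northcott's theorem handles the finitely many $t\in T$.\qed

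\begin{remark}\label{rem:polarized}
Let $\mathcal X\to B$ be flat and projective with geometrically integral generic fibre. Let $f$ be a $B$-endomorphism with $f^*\cL\cong\cL^{\otimes q}$ for a relatively ample $\cL$ and some $q\geq2$. By Theorem~\ref{thm:embed}, after removing finitely many parameters, $f$ is the restriction of a family on a projective space. Northcott's theorem applies at the removed parameters, so Theorem~\ref{thm:main} holds for $(\mathcal X,f)$. For multiplication by $\ell$ on an abelian scheme and $m=1$, we recover the bound of Cadoret and Tamagawa on $\ell$-primary torsion.
\end{remark}

\subsection{Proof of Corollary \ref{cor:MS}}
Let $L$ be a finite extension of $\Q_p$. By Fakhruddin \cite{Fak01}, if an endomorphism of $\P^N_L$ has good reduction, then the periods of its periodic points in $\P^N(L)$ are bounded in terms of $L$ and $N$. The completions of the fields $K(t,x)$ above $p$ have bounded degree over $\Q_p$, so only finitely many fields $L$ occur. The eventual periods in (1) are therefore bounded, and Theorem~\ref{thm:main} applies.

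For (2), spread out the compactification of $B$ over a ring of $S$-integers of $K$. We do this so that the points at infinity form a finite \'etale divisor and $f$ extends to its complement. By the Chebotarev density theorem, there is a prime $\mathfrak p$ modulo which every closed point of this divisor has degree greater than $D$. A parameter $t$ of degree at most $D$ cannot reduce to such a point. So $f_t$ has good reduction above $\mathfrak p$, and (1) applies.\qed

\begin{example}
Let $F_0$ and $F_1$ be $(N+1)$-tuples of forms of degree $q$ over $K$, and let $f_t$ be given by $F_0+tF_1$. Suppose that the resultant of $F_0+tF_1$ is irreducible in $K[t]$ and has the expected degree $(N+1)q^N$. By the theorems of Bertini and Hilbert, this holds for all pairs $(F_0,F_1)$ outside a thin set.

Take $B$ to be $\P^1$ with the roots of the resultant removed. The Galois group acts transitively on these roots, so some element fixes none of them. By Corollary~\ref{cor:MS}(2) with $D=1$, the number of $K$-rational preperiodic points of $f_t$ is bounded independently of $t\in K$.
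\end{example}

\end{document}
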